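\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\resto}{{\mathcal R}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\bz}{{\boldsymbol\zeta}}
\newcommand{\ba}{{\mathbf a}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\im{{\rm i}}
\numberwithin{equation}{section}

\begin{document}

\title{On the asymptotic stability of the ground states of the pure power NLS in $\R^3$ for $2<p<7/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
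\maketitle

\begin{abstract}
We prove that the ground states of $\im u_t=-\Delta u-|u|^{p-1}u$ in $\R^3$ are asymptotically stable, with scattering in $H^1$, for all $p$ between the Strauss exponent $2$ and the mass critical exponent $7/3$, except possibly for a discrete set. We assume no symmetry of the data, no spectral hypothesis and no Fermi Golden Rule.
\end{abstract}

\section{Introduction}

Our purpose is to carry out the asymptotic stability theory of solitons, without its usual unverified hypotheses, for the equation
\begin{equation}\label{NLS}
\im u_t=-\Delta u-|u|^{p-1}u,\qquad (t,x)\in\R\times\R^3,\qquad 2<p<7/3 .
\end{equation}
The ground states $e^{\im\omega t}Q_\omega$ are orbitally stable exactly when $p<7/3$, see \cite{CL,W2,Caz}. The lower bound $2$ is the exponent above which Strauss \cite{St} proved scattering of small solutions by means of the decay of the $L^{p+1}$ norm.

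The main result is Theorem \ref{th:main}. There is a set $\mathcal E$, with no accumulation points in $(2,7/3)$, such that if $p\notin\mathcal E$ and $u(0)-Q_1$ is small in $H^1\cap L^q$, where $q<3(p-1)/2$, then
\[
u(t)=e^{\im\vartheta(t)+\frac\im2v_+\cdot(x-y(t))}Q_{\omega_+}(x-y(t))+e^{\im t\Delta}\eta_++o_{H^1}(1)\quad\text{as }t\to+\infty .
\]
The bound on $q$ is the one suggested by scaling: for $q>3(p-1)/2$ there are solitons of arbitrarily small $H^1\cap L^q$ norm.

Cuccagna \cite{Cu1,Cu2,Cu0} and Bambusi \cite{Bam} built a general theory of asymptotic stability on Darboux coordinates and Birkhoff normal forms, after the work in \cite{Si,BP,SW}. Cuccagna and Maeda \cite{CM2} later simplified it with their refined profiles. The theory is conditional. It assumes that the linearization has no embedded eigenvalues and no threshold resonances, and that certain coefficients do not vanish. The latter is the \textit{Fermi Golden Rule} (FGR), see the survey \cite{CM1}. The theory also requires a smooth nonlinearity for which small $H^1$ solutions scatter, and this excludes every orbitally stable pure power.

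For pure powers and related models on the line there are results based on virial inequalities, see \cite{Ma,Ri,CM3,CM4}. In particular \cite{CM4} treats an FGR of third order for generic $p$. In $\R^3$, Kirr and M\i zrak \cite{KM} allow subcritical powers, but for small states trapped by a potential. Schlag \cite{Sch} constructs a stable manifold for the unstable cubic ground state. We are not aware of a published proof of asymptotic stability for an orbitally stable pure power ground state in any dimension $d\ge2$.

On the spectral side, Kim \cite{Kim} recently excluded embedded eigenvalues for all energy subcritical powers, and we use his theorem. It does not address internal modes or thresholds. In $\R^3$ these were studied with the help of a computer for $p=3$ in \cite{CHS}. For $p=7/3$ they were excluded by Li \cite{Li}, who relies on a numerically verified coercivity property and points out that his method should extend to nearby powers. For general $p$ there are the numerical pictures of \cite{CGNT}, where the rigorous count of the internal modes for $d\ge2$ is listed as open.

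The proof has three parts, none of which is perturbative in $p$.

In Sect.~\ref{sec:spec} we show that for every $p\in(2,7/3)$ there is exactly one internal mode, of frequency $\lambda(p)\in(0,1)$, and no resonance. We also bound $\lambda$ from below. The starting point is that the first three derivatives of $Q_1^{-(p-1)/2}$ with respect to $|x|^2$ are nonnegative. No computer is needed.

In Sect.~\ref{sec:FGR} we prove the FGR. Its order is the least $N$ with $N\lambda>1$, and it is unbounded as $p\to7/3$. We continue the coefficient of order $n$ analytically in $p$, also where $n\lambda<1$. If it vanished identically, then an integral behaving like $\delta^{p-2}$ as $\delta\to0$ would be meromorphic, or else the coefficient of order $n-1$ would vanish too. So here the lack of smoothness of the nonlinearity helps.

In Sect.~\ref{sec:coo}--\ref{sec:main} we treat the dynamics. The coordinates are an adaptation of the refined profiles of \cite{CM2}, and the treatment of the motion of the soliton in the linear estimates follows Beceanu \cite{Bec}. Ordinary Strichartz estimates do not control a subcritical power, so we add a weight $t^\alpha$. The nonlinearity requires $\alpha>\frac1{p-1}-\frac34$, while the slow decay of the internal mode requires $\alpha<\frac1{2N-2}$. Our lower bound on $\lambda$ says that these conditions are compatible.

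The argument does not locate $\mathcal E$, so it does not decide the case of an individual prescribed $p$. The range $p\le2$ is not treated.

\section{Set up}

\begin{itemize}
\item We set $r=|x|$, $F(u)=|u|^{p-1}u$ and
\[
k=\frac2{p-1}\in\Big(\frac32,2\Big),\qquad \sigma=k-\frac32\in\Big(0,\frac12\Big),\qquad \theta=\frac{3(p-1)}{2(p+1)}=\frac3{2\sigma+5}.
\]
\item For scalar functions $\langle f,g\rangle=\Re\int f\overline g$ and $\Omega(f,g)=\langle\im f,g\rangle$. For vectors $Y=(Y^+,Y^-)$ we use the bilinear pairing $(Y,G)=\int (Y^+G^++Y^-G^-)$. We denote by $\sigma_1,\sigma_3$ the usual Pauli matrices.
\item $Q$ is the unique positive radial $H^1$ solution of $-\Delta Q+Q=Q^p$, see \cite{Kw}. It satisfies $Q'<0$, $Q\sim\langle r\rangle^{-1}e^{-r}$ and $Q'/Q\to-1$. We set
\[
Q_\omega=\omega^{k/2}Q(\sqrt\omega\,\cdot),\quad V=Q^{p-1},\quad \Lambda Q=kQ+rQ',\quad \Lambda_0Q=\Lambda Q-\sigma Q .
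\]
\item We set $M=\int Q^2$, $K=\int|\nabla Q|^2$ and $P=\int Q^{p+1}$. The Pohozaev identities read $K=\theta P$ and $M=(1-\theta)P$.
\item The letter $\delta$ denotes small positive constants.
\end{itemize}

\subsection{The linearization}

Set $L_-=-\Delta+1-V$, $L_+=-\Delta+1-pV$ and
\[
\M=\frac12\begin{pmatrix}p+1&p-1\\p-1&p+1\end{pmatrix},\qquad \cL_\mu=-\Delta+1-\mu\sigma_3-V\M,\qquad \cH=\sigma_3\cL_0 .
\]
We have $\sigma_1\cH=-\cH\sigma_1$. For $Y=(f+g,f-g)$ the equation $\cH Y=\mu Y$ is
\begin{equation}\label{eq:eig}
L_+f=\mu g,\qquad L_-g=\mu f .
\end{equation}
We will use the following known facts.
\begin{itemize}
\item[(K1)] (\cite{W1,Kw}, \cite[Sect.~2.1]{CGNT}.) We have $L_-\ge0$, $\ker L_-=\text{Span}\{Q\}$ and $\ker L_+=\text{Span}\{\partial_jQ\}$, and $L_+\ge0$ on $Q^\perp$. Furthermore
\[
L_+\Lambda Q=-2Q,\qquad L_-(r^2Q)=-4\Lambda_0Q,\qquad L_-(x_jQ)=-2\partial_jQ .
\]
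All this holds also for $p=7/3$. We write $L_-^{-1}$ for the inverse of $L_-$ on $Q^\perp$, composed with the orthogonal projection on $Q^\perp$.
\item[(K2)] (\cite{W1}, \cite[Sect.~2]{CGNT}.) The spectrum of $\cH$ is real and its essential part is $\R\setminus(-1,1)$. The generalized kernel is spanned by the $(h,\overline h)$ with $h=\im Q,\Lambda Q,\partial_jQ,\im x_jQ$. The number
\begin{equation}\label{eq:lambda}
\lambda^2:=\inf\big\{\langle L_+f,f\rangle/\langle L_-^{-1}f,f\rangle:\ 0\ne f\in H^1\text{ radial},\ f\perp Q\big\}
\end{equation}
is positive. If $\lambda<1$, then $\lambda$ is an eigenvalue of $\cH$ with a radial eigenfunction.
\item[(K3)] (\cite[Theorem 1.1]{Kim}.) $\cH$ has no $L^2$ eigenfunction with real eigenvalue $\mu$, $|\mu|>1$.
\item[(K4)] (\cite{Caz,W2}.) Equation \eqref{NLS} is globally well posed in $H^1$, and $u,\nabla u$ have finite Strichartz norms on bounded intervals. If $\|u(0)-Q\|_{H^1}\le\epsilon\ll1$, then $\inf_{\vartheta,y}\|u(t)-e^{\im\vartheta}Q(\cdot-y)\|_{H^1}\le C\epsilon$ for all $t$.
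\end{itemize}

\section{The spectrum of $\cH$}\label{sec:spec}

In this section we count the internal modes and exclude resonances. All functions are real valued.

\subsection{The shape of the ground state}

Consider $U=Q^{-1/k}$ as a function of $s=r^2$. It is smooth on $[0,\infty)$. Let $U_j=\partial_s^jU$. We have $U_1>0$.

\begin{lemma}\label{lem:U}
We have $U_2\ge0$ and $U_3\ge0$.
\end{lemma}
\proof The equation of $Q$ becomes
\begin{equation}\label{eq:U1}
4sUU_2+6UU_1-4(k+1)sU_1^2+(U^2-1)/k=0 .
\end{equation}
Differentiating we get
\begin{equation}\label{eq:U2}
4sUU_3+[10U-4(2k+1)sU_1]U_2=U_1Z_2,\qquad Z_2:=(4k-2)U_1-2U/k .
\end{equation}
We differentiate again and eliminate the term $4(2k+1)sU_2^2$ by means of \eqref{eq:U2}. This gives
\begin{equation}\label{eq:U3}\begin{aligned}
&4sUU_4+[14U-8ksU_1-4sUU_2/U_1]U_3=U_1^2Z_3,\\
&Z_3:=(12k-8)U_2/U_1+10UU_2^2/U_1^3-2/k .
\end{aligned}\end{equation}
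Set $g_2=s^{5/2}U^{-2k-1}U_2$ and $g_3=s^{7/2}U^{-2k}U_3/U_1$. By \eqref{eq:U2}--\eqref{eq:U3}, $\partial_sg_j$ has the sign of $Z_j$. Both $g_j$ vanish at $0$. They also vanish at infinity, because $U^{-2k}=Q^2$ decays exponentially while $U_j/U$ and $U/U_1$ grow at most polynomially.

Suppose that $Z_j$ is strictly decreasing on every interval where $g_j<0$. On a maximal such interval $g_j$ vanishes at both ends, so $Z_j$ takes a negative value and later a positive one. This is impossible, hence $g_j\ge0$.

For $j=2$ we have $\partial_sZ_2=(4k-2)U_2-2U_1/k<0$ where $U_2<0$. So $U_2\ge0$. Next,
\[
\partial_sZ_3=\Big(\frac{12k-8}{U_1}+\frac{20UU_2}{U_1^3}\Big)U_3+(18-12k)\frac{U_2^2}{U_1^2}-\frac{30UU_2^3}{U_1^4}
\]
is negative where $U_3<0$, since $U_2\ge0$ and $k>3/2$. So $U_3\ge0$. \qed

\begin{lemma}\label{lem:shape}
Write $U/U(0)=1+as+\beta a^2s^2+O(s^3)$ and $V_0=V(0)$.
\begin{itemize}
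\item[(1)] We have $V_0=1+6ka=ka(2k+5-10\beta)$ and $\beta>0.09$.
\item[(2)] We have $V\le c\,b(1+br^2)^{-2}$ for some $b>0$ and $c<15$.
\item[(3)] Set $\rho^2=\frac23kar^2$, $W(\rho)=\frac{3pV_0}{2ka}\frac{Q(r)}{Q(0)}$ and $D(y)=1+y+0.09y^2$. Then $W(0)\le24.85$, the function $W(\rho)D(\rho^2)^{3/2}$ is nonincreasing, and $\log(\rho W)$ is concave.
\end{itemize}
\end{lemma}
\proof At $s=0$, \eqref{eq:U1} gives $V_0=1+6ka$ and \eqref{eq:U2} gives $1/(ka)=2k-1-10\beta$. By \eqref{eq:U3} we have $Z_3(0)\ge0$, that is
\[
20\beta^2+(12k+2)\beta\ge2k-1 .
\]
Since $\beta\ge0$, this yields $\beta>0.09$, and $\beta\ge0.1$ when $k\ge7/4$. Claim (1) follows.

By Lemma \ref{lem:U} we have $V\le V_0(1+y+\beta y^2)^{-2}$ with $y=as$. If $k\le7/4$, then $V_0/a\le13.3$ and we take $b=a$. If $k\ge7/4$, then $V_0/a\le16$ and $1+y+\beta y^2\ge0.9+1.2y$, so we take $b=4a/3$ and $c=16/1.08$. This proves (2).

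We have $W(0)\le\frac32(2k+8.1+8.2/k)\le24.85$. Write $U/U(0)=D(as)+R(s)$. Then $R(0)=R'(0)=0$ and $R''$ is nonnegative and nondecreasing, so $sR'\ge2R\ge0$. Since $yD'\le2D$ and $D'/D$ is decreasing,
\[
U_1/U\ge a(D'/D)(as)\ge a(D'/D)(\rho^2).
\]
This says $-\frac{d}{d(\rho^2)}\log W\ge\frac32(D'/D)(\rho^2)$, which is the stated monotonicity. Finally let $\chi=rQ$, so that $\chi''=(1-V)\chi$. The function $\chi'^2-\chi\chi''$ has derivative $V'\chi^2<0$ and vanishes at infinity. Hence it is positive and $\log\chi$ is concave. \qed

\begin{lemma}\label{lem:forms}
There are $0<r_1<r_2$ such that the following holds for nonzero functions in $\dot H^1$.
\begin{itemize}
\item[(1)] If $g$ is radial and $g\perp Q$, then $\int Vg^2<\int|\nabla g|^2$.
\item[(2)] If $f$ is radial, $f\perp Q$ and $f(r_1)=f(r_2)$, then $p\int Vf^2<\int|\nabla f|^2$.
\item[(3)] The inequality in (2) holds on a subspace of codimension $3$ of the space of functions with vanishing spherical means.
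\end{itemize}
\end{lemma}
\proof By stereographic projection, the eigenvalues $c$ of $-\Delta\psi=c\,b(1+br^2)^{-2}\psi$ in $\dot H^1$ are $3,15,35,\dots$, with multiplicities $1,4,9,\dots$. Each eigenspace contains exactly one radial function up to a factor, namely
\begin{equation}\label{eq:S3}
r^{-1}\sqrt{1+br^2}\,\sin\big(\sqrt{c+1}\arctan(\sqrt b\,r)\big).
\end{equation}

By Lemma \ref{lem:shape}(2), the form $\int(|\nabla g|^2-Vg^2)$ is positive definite on a radial subspace of codimension one. It equals $-M$ at $Q$, and $g\perp Q$ means that $g$ is orthogonal to $Q$ for this form. This proves (1).

Now we use the variable $\rho$. Since $p>2$, the rescaled potential $pV$ is bounded by $W$. We have $D^3\ge1+3y+3.27y^2+1.54y^3+0.29y^4\ge(1+5y/7)^4$, coefficient by coefficient. So, with $b=5/7$,
\begin{equation}\label{eq:W35}
W\le24.85\,(1+b\rho^2)^{-2}=0.994\cdot35\,b\,(1+b\rho^2)^{-2}.
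\end{equation}
This proves (3).

Let $\rho_1^2=7/15$ and $\rho_2^2=21/5$. These give the two zeros of \eqref{eq:S3} for $c=35$ and $b=5/7$, and we let $r_1,r_2$ be the corresponding values of $r$. For $f$ as in (2) set $h=f-f(r_1)$. Since $\int Wf=0$, we have $\int Wf^2\le\int Wh^2$. It remains to prove
\begin{equation}\label{eq:h}
\int Wh^2\rho^2d\rho\le c_*\int h'^2\rho^2d\rho\quad\text{for some }c_*<1
\end{equation}
on each of $(0,\rho_1)$, $(\rho_1,\rho_2)$ and $(\rho_2,\infty)$, knowing that $h(\rho_1)=h(\rho_2)=0$. On the first two intervals this follows from \eqref{eq:W35}, because \eqref{eq:S3} has no zeros inside them.

On the third interval $h$ need not decay. We have $D(\rho_2^2)=6.7876$ and $D'(\rho_2^2)=1.756$. By Lemma \ref{lem:shape}(3),
\[
\rho_2^2W(\rho_2)\le\frac{24.85\cdot4.2}{6.7876^{3/2}}<B:=5.91,
\]
\[
-\rho\,\partial_\rho\log(\rho W)\big|_{\rho_2}\ge\frac{3\cdot4.2\cdot1.756}{6.7876}-1>\gamma:=\frac94 .
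\]
Set $\rho=\rho_2(1+\tau)$. Concavity gives $\rho^2W\le B(1+\tau)e^{-\gamma\tau}=:n(\tau)$. The form $\int_0^\infty(1+\tau)^2h_\tau^2d\tau$ with $h(0)=0$ has Green function $\min\{\frac\tau{1+\tau},\frac{\tau'}{1+\tau'}\}$. The best constant in \eqref{eq:h} is at most the Hilbert--Schmidt norm of this kernel on $L^2(n\,d\tau)$. Since $\int_\tau^\infty n\le(\gamma^{-1}+\gamma^{-2})n(\tau)$, the square of that norm is at most
\[
2B^2(\gamma^{-1}+\gamma^{-2})\int_0^\infty\tau^2e^{-2\gamma\tau}d\tau=\frac{B^2(1+\gamma^{-1})}{2\gamma^4}<0.99 .
\]
This proves (2). \qed

\subsection{The internal mode}

\begin{theorem}\label{th:spec}
Let $2<p<7/3$. Then $0<\lambda<1$ and $\lambda^2\le16\sigma/3$. The only eigenvalues of $\cH$ are $0$ and $\pm\lambda$. The eigenvalue $\lambda$ is algebraically simple, with a real radial eigenfunction $\xi$ such that $(\sigma_3\xi,\xi)=1$. The equation $\cH Y=Y$ has no nonzero solution in $\dot H^1\times H^1$.
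\end{theorem}
\proof We have $\Lambda_0Q\perp Q$ and $L_+\Lambda_0Q=-2Q+\sigma(p-1)Q^p$. Therefore
\begin{equation}\label{eq:test}\begin{aligned}
&\langle L_+\Lambda_0Q,\Lambda_0Q\rangle=\sigma(p-1)K,\\
&c_0:=\langle L_-^{-1}\Lambda_0Q,\Lambda_0Q\rangle=\frac14\int r^2Q^2\ge\frac{9M^2}{16K},
\end{aligned}\end{equation}
by the uncertainty inequality. Then \eqref{eq:lambda} gives $\lambda^2\le16\sigma/((2\sigma+3)(1+\sigma)^2)<1$. By (K2), $\lambda$ is an eigenvalue.

On the pairs $(f,g)\in\dot H^1\times\dot H^1$ with $f-g\in L^2$ consider the form
\[
\mathfrak q(f,g)=\int|\nabla f|^2-pVf^2+|\nabla g|^2-Vg^2+(f-g)^2 .
\]
Let $\mathbb S$ be the span of the solutions of \eqref{eq:eig} with $0<\mu\le1$, taken in $L^2$ if $\mu<1$ and in the domain of $\mathfrak q$ if $\mu=1$. A solution with $\mu=1$ is $\mathfrak q$--orthogonal to everything. A solution with $\mu<1$ satisfies
\[
\mathfrak q\big((f,g),(\tilde f,\tilde g)\big)=(\mu-1)\big(\langle g,\tilde f\rangle+\langle f,\tilde g\rangle\big),\qquad \mu\langle f,g\rangle=\langle L_-g,g\rangle>0 .
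\]
So solutions with different $\mu$ are $\mathfrak q$--orthogonal, and $\mathfrak q\le0$ on $\mathbb S$. By (K1), the elements of $\mathbb S$ satisfy $f\perp Q,x_jQ$ and $g\perp\Lambda Q,\partial_jQ$. The space $\mathbb S$ splits into a radial part and a part with vanishing spherical means.

Let $(f,g)\in\mathbb S$ be radial with $f(r_1)=f(r_2)$. Write $g=g_1+cQ$ with $g_1\perp Q$. Since $f\perp Q$ we have $\mathfrak q(f,g_1)=\mathfrak q(f,g)\le0$. Lemma \ref{lem:forms} gives $f=g_1=0$, and then $c=0$ because $\langle Q,\Lambda Q\rangle=\sigma M\ne0$. So the radial part has dimension one.

For vanishing spherical means, we set $Y^\pm=f\pm g$ and use $V\le pV$ to get
\[
2\mathfrak q\ge\int\big(|\nabla Y^+|^2-pV(Y^+)^2\big)+\langle(L_++1)Y^-,Y^-\rangle .
\]
By (K1) and Lemma \ref{lem:forms}(3), $\mathfrak q$ is positive definite on a subspace of codimension $3$. The three pairs $(\partial_jQ,-x_jQ/2)$ have $\mathfrak q=-M/4$, and they are $\mathfrak q$--orthogonal to each other and to $\mathbb S$. So the nonradial part of $\mathbb S$ is trivial.

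The eigenvalue $\lambda$ has no Jordan block because $(\sigma_3\xi,\xi)=4\langle f,g\rangle>0$. We conclude by (K2), (K3) and the symmetry $\sigma_1$. \qed

\begin{lemma}\label{lem:lower}
We have $\lambda>\min\{\sigma,1/3\}$. Consequently, if $n\in\N$ and $n\lambda<1$, then $n\sigma<1$.
\end{lemma}
\proof Let $0=\gamma_1<\gamma_2<\dots$ be the radial eigenvalues of $L_-e=\gamma Ve$. We bound $\gamma_2$ with a monotone test function, in the manner of \cite{CW}. In this proof primes are derivatives in $r$.

Let $\mathcal Ah=Q^{-p}L_-(Qh)$ and $h=Q^j$ with $j=6/(5k)$. Then $\mathcal Ah=jQ^j[1-U^2-(j+1)k^2U'^2]$, and
\[
\Upsilon:=\frac{(\mathcal Ah)'}{h'}=j+\frac4{5k}U^2+2\Big(k+\frac65\Big)\Big(UU''-\frac35U'^2\Big).
\]
Consider
\[
J_1=2UU''-U'^2,\qquad J_2=3UU''-(k+1)U'^2+(U^2-1)/k .
\]
By Lemma \ref{lem:U} we have $J_1'=2UU'''\ge0$, and $J_2=8sUU_2\ge0$ by \eqref{eq:U1}. So both attain their minimum at $r=0$. With $c_2=\frac1{5(2k-1)}\le\frac1{10}$ and $c_1=\frac{1-3c_2}2$ we have
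\[
UU''-\tfrac35U'^2=c_1J_1+c_2J_2-c_2(U^2-1)/k .
\]
Since $2(k+\frac65)c_2<\frac45$ and $U$ increases, $\Upsilon$ is minimal at $0$. By Lemma \ref{lem:shape}(1),
\[
\Upsilon\ge\Upsilon(0)=(p-1)\Big(1+\frac{2k}{2k+5-10\beta}\Big)\ge(p-1)\frac{10.1}{7.1}.
\]
We claim $\gamma_2\ge\Upsilon(0)$. Otherwise $\psi=(\mathcal A-\gamma_2)h$ is strictly decreasing. The second eigenfunction $e$ changes sign exactly once, say at $r_0$, and $\int Q^pe=\int Q^pe\psi=0$. This is absurd, since $e\,(\psi-\psi(r_0))$ has constant sign. Hence $1-(p-1)/\gamma_2>0.29$.

Let $f\perp Q$ be radial, and write $f=tQ+f_1$ with $f_1\perp Q^p$. The bound on $\gamma_2$ gives
\[
\langle L_+f,f\rangle\ge0.29\langle L_-f,f\rangle-(p-1)t^2P .
\]
The Cauchy--Schwarz inequality for $L_+$ on $Q^\perp$ gives
\[
\langle L_+f,f\rangle\ge\frac{\langle L_+\Lambda_0Q,f\rangle^2}{\sigma(p-1)K}=\frac\sigma\theta(p-1)t^2P .
\]
By Lemma \ref{lem:forms}(1), $\langle L_-f,f\rangle\ge\|f\|_{L^2}^2\ge\langle L_-^{-1}f,f\rangle$. Therefore $\lambda^2\ge0.29\,\sigma/(\sigma+\theta)$. For $\sigma\le1/3$ we have $\sigma+\theta\le44/51$, so this lower bound exceeds $\sigma/3\ge\sigma^2$. It is increasing in $\sigma$, so it exceeds $1/9$ for $\sigma\ge1/3$. In the latter case $n\lambda<1$ forces $n\le2$, and $2\sigma<1$. \qed

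\section{The Fermi Golden Rule}\label{sec:FGR}

In this section $p$ varies and all functions are radial. Our goal is Theorem \ref{th:FGR}.

\subsection{Homological equations}

Let $X_\gamma=e^{-\gamma\langle x\rangle}L^2$ and $X^2_\gamma=e^{-\gamma\langle x\rangle}H^2$. For $\mu>0$ we set $\kappa=\sqrt{1-\mu}$, with $\Re\kappa\ge0$. We write $\kappa_n$ when $\mu=n\lambda$.

\begin{lemma}\label{lem:fred}
Let $\mu>0$.
\begin{itemize}
\item[(1)] Let $\mu<1$ and $|\gamma|<\kappa$. Then $\cL_\mu:X^2_\gamma\to X_\gamma$ is an isomorphism if $\mu\ne\lambda$, and has range $\{G:(G,\xi)=0\}$ if $\mu=\lambda$. The operators $L_\pm^{-1}$ are bounded from $X_\gamma$ to $X^2_\gamma$ for $|\gamma|<1$.
\item[(2)] Let $\mu\ne\lambda$ and $\Re\kappa<\gamma<1$. Then $\cL_\mu:X^2_{-\gamma}\to X_{-\gamma}$ is onto, and its kernel is spanned by one function $e_\mu$, independent of $\gamma$. The map $\cL_\mu:X^2_\gamma\to X_\gamma$ is one to one with range $\{G:(G,e_\mu)=0\}$.
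\end{itemize}
\end{lemma}
\proof After multiplication by $r$, the operator $-\Delta+\kappa^2$ becomes $-\partial_r^2+\kappa^2$ on the half line with the Dirichlet condition. It is invertible for $|\gamma|<\Re\kappa$. For $\gamma>\Re\kappa$ it is one to one, and its range is the annihilator of $\kappa^{-1}\sinh\kappa r$. The operator $-\Delta+1+\mu$ is invertible for $|\gamma|<1$, and $V\M$ is a compact perturbation. So for $\gamma\ge0$ the index is $0$ in (1) and $-1$ in (2). The kernels are given by Theorem \ref{th:spec} and (K1). Negative weights follow by duality. \qed

\medskip
We need the behavior at infinity of the solutions of $\cL_\mu Y=G$, for $0<\mu<1$ and $G=O(e^{-\gamma r})$ with some $\gamma>\kappa$. Set
\begin{equation}\label{eq:b}
S=r(V\M Y+G)^+,\qquad b_Y(\varkappa)=Y^+(0)-\int_0^\infty e^{-\varkappa r}S\,dr .
\end{equation}
We have $(-\partial_r^2+\kappa^2)(rY^+)=S$ and $V=O(e^{-(p-1)r})$. Variation of constants then gives the following. If $Y\in X^2_{-\gamma}$ for all $\gamma>\kappa$, then
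\begin{equation}\label{eq:grow}
Y=r^{-1}e^{\kappa r}\big[(c_Y,0)+O(e^{-\delta r})\big],\qquad c_Y=\frac{b_Y(\kappa)}{2\kappa}.
\end{equation}
If $Y\in L^2$, then
\begin{equation}\label{eq:tail}\begin{aligned}
&Y=r^{-1}e^{-\kappa r}\big[(t_Y,0)+O(e^{-\delta r})\big],\\
&t_Y=\int_0^\infty\frac{\sinh\kappa r}\kappa S\,dr=-\frac{b_Y(-\kappa)}{2\kappa}.
\end{aligned}\end{equation}
In the same way $Q=c_Qr^{-1}e^{-r}(1+O(e^{-\delta r}))$ with $c_Q>0$. Let $\mu\ne\lambda$. By Lemma \ref{lem:fred}, $c_Y=0$ if and only if $Y\in L^2$, and in that case $t_Y=0$ if and only if $(G,e_\mu)=0$. In particular $c_{e_\mu}\ne0$.

We say that a family is \textit{analytic} if near each real $p$ it extends holomorphically with values in the relevant weighted space. The family $Q$ is analytic for $2<p\le7/3$ in the norm $\sup\langle r\rangle e^r|f|$. Indeed $(p,f)\mapsto f-(1-\Delta)^{-1}f^p$ is holomorphic near $Q$ in this norm, and the implicit function theorem applies by (K1).

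Hence $V$ is analytic, and so are the simple eigenvalue $\lambda$ and $\xi$. For $n\ge2$, Lemma \ref{lem:fred}(2) shows that $e_{n\lambda}$ and a right inverse of $\cL_{n\lambda}$ can be chosen analytic near any $p$, \textit{including the points where $n\lambda=1$}. When $Y$ and $G$ are analytic, the integral formulas show that the coefficients and remainders in \eqref{eq:grow}--\eqref{eq:tail} are holomorphic in $p$, with locally uniform bounds. The same is true for $Q$. Notice also that $\lambda$ is not constant, since $\lambda\to0$ as $p\to7/3$.

Set $\mathbf Q=(Q,Q)$ and $\mathbf F(w)=(w^+w^-)^{(p-1)/2}w$. We look for a formal series $w=\mathbf Q+\sum_{j\ge1}z^jA_j$, with $A_1=\xi$, which solves
\begin{equation}\label{eq:formal}
\lambda\sigma_3z\partial_zw=(-\Delta+1)w-\mathbf F(w).
\end{equation}
Writing $[z^n]$ for the coefficient of $z^n$, this means
\begin{equation}\label{eq:hom}
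\cL_{n\lambda}A_n=G_n:=[z^n]\,\mathbf F\Big(\mathbf Q+\sum_{j<n}z^jA_j\Big),\qquad n\ge2 .
\end{equation}
As long as $n\lambda<1$ we let $A_n$ be the $L^2$ solution. The components of $G_n$ are combinations of terms $Q^{p-l}A^\pm_{j_1}\cdots A^\pm_{j_l}$ with $j_1+\dots+j_l=n$. Since $\kappa_n>1-n\lambda$, Lemma \ref{lem:fred}(1) gives by induction $A_n\in X^2_\gamma$ for some $\gamma>1-n\lambda$, and
\begin{equation}\label{eq:Abound}
|A_n|\lesssim Qe^{n\lambda r},\qquad |G_n|\lesssim Q^pe^{n\lambda r}.
\end{equation}
The function $G_n$ is defined and analytic on $\mathcal J_n=\{p\in(2,7/3):(n-1)\lambda<1\}$. On this set $n\lambda+\Re\kappa_n<2<p$. So the following makes sense.

\begin{definition}\label{def:E}
For $n\ge2$ and $p\in\mathcal J_n$ we set $\Gamma_n(p)=(G_n,e_{n\lambda})$. It is analytic, and it is determined up to a nonvanishing factor. We denote by $\mathcal E$ the set of the $p\in(2,7/3)$ such that either $1/\lambda\in\N$, or $\Gamma_N(p)=0$ for the integer $N$ with $(N-1)\lambda<1<N\lambda$.
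\end{definition}

\subsection{The mass critical limit}

\begin{lemma}\label{lem:limit}
Fix $n\ge2$. For $p$ sufficiently close to $7/3$ we have $t_\xi\ne0$ and $\Gamma_n\ne0$.
\end{lemma}
\proof Here $O(1)$ refers to the limit $p\to7/3$. For functions it is meant in $X_\gamma$, or $X_\gamma^2$, for every $\gamma<1$. The operators $L_\pm^{-1}$ are uniformly bounded. A product $Q^{p-l}h_1\cdots h_l$ of functions which are $O(1)$ in the spaces $X^2_\gamma$ is bounded in $X_\gamma$ for every $\gamma<2$.

Write $\xi=(f+g,f-g)$. By \eqref{eq:eig}, the component of $g$ orthogonal to $Q$ is $O(\lambda^2\|g\|)$. So, changing the normalization of $\xi$, we may assume $g-Q\perp Q$.

We look for the solution of \eqref{eq:formal} in the form
\[
w^\pm=e^{\pm\phi}(R\pm\lambda\psi),\qquad R=Q_{1-\nu}+\lambda^2h,\qquad \lambda z\partial_z\phi=\nu,\qquad\phi|_{z=0}=0 .
\]
Here $(\nu,h,\psi)=\sum_{j\ge1}(\lambda z)^j(\nu_j,h_j,\psi_j)$, the $\nu_j$ are numbers and $\psi_j\perp Q$. With $T=-\Delta+1-\nu-(R^2-\lambda^2\psi^2)^{(p-1)/2}$, equation \eqref{eq:formal} becomes
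\begin{equation}\label{eq:Rpsi}
TR=\lambda^2z\partial_z\psi,\qquad T\psi=z\partial_zR .
\end{equation}
Suppose that \eqref{eq:Rpsi} has been solved up to order $j-1$ with coefficients $O(1)$. We divide the first equation by $\lambda^2$, using the equation of $Q_{1-\nu}$, and we project the second on $Q^\perp$. At order $j$ we get
\[
h_j=jL_+^{-1}\psi_j+O(1),\qquad \psi_j=jL_-^{-1}\big(-\tfrac12\nu_j\Lambda Q+\lambda^2h_j\big)+O(1),
\]
where the $O(1)$ terms are known. This determines $h_j$ and $\psi_j$ in terms of $\nu_j$. With the $c_0$ of \eqref{eq:test},
\[
\langle Q,h_j\rangle=\tfrac14j^2\big(c_0+O(\lambda^2)\big)\nu_j+O(1).
\]
One scalar equation remains. Since $T$ is symmetric,
\[
\int(T\psi-z\partial_zR)R-\int(TR-\lambda^2z\partial_z\psi)\psi=-\tfrac12z\partial_z\int(R^2-\lambda^2\psi^2).
\]
So that equation is $[z^j]\int(R^2-\lambda^2\psi^2)=0$. By $\int Q_{1-\nu}^2=(1-\nu)^\sigma M$ it reads
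\begin{equation}\label{eq:nu}
\Big(\frac{j^2c_0}2-\frac{\sigma M}{\lambda^2}+O(\lambda^2)\Big)\nu_j=O\Big(1+\frac\sigma{\lambda^2}\Big).
\end{equation}
For $j=1$ there are no known terms, and the system is the eigenvalue problem, solved by $\xi$ with $\nu_1=1$. Hence $\sigma M/\lambda^2=c_0/2+O(\lambda^2)$. For $j\ge2$ the coefficient in \eqref{eq:nu} is then $(j^2-1)c_0/2+O(\lambda^2)$. So we can solve at order $j$, with $(\nu_j,h_j,\psi_j)=O(1)$.

It follows that $\phi=z+O(\lambda)$ and $w^\pm=e^{\pm z}Q+O(\lambda)$, coefficient by coefficient. By uniqueness $A_j=[z^j]w$. Therefore $[z^j]\mathbf F(w)^+=Q^p/j!+O(\lambda)$ in $X_\gamma$ for $\gamma<2$. By \eqref{eq:tail},
\[
t_{A_j}=\frac1{j!}\int_0^\infty r\sinh r\;Q^p\,dr+o(1)>0 .
\]
We take $j=1$ and $j=n$. \qed

\subsection{Continuation in the exponent}

Lemma \ref{lem:limit} would suffice if $\mathcal J_n$ were connected. We do not know that $\lambda$ is monotone, so we need a second mechanism. It is based on the following remark.

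\begin{lemma}\label{lem:sing}
Let $d(p)$ be analytic near $p_1\in(2,7/3)$, with $d(p_1)=0$ and $d>0$ to the left of $p_1$. Then $\int_1^\infty r^{1-p}e^{-d(p)r}dr$, defined for $p<p_1$, has no meromorphic extension to a neighborhood of $p_1$.
\end{lemma}
\proof The integral equals $\Gamma(2-p)d^{p-2}$ plus an analytic function, where $\Gamma$ is Euler's function. The logarithmic derivative of $d^{p-2}$ is $\log d+(p-2)d'/d$, which is not meromorphic at $p_1$. \qed

\medskip
For $n\ge2$ we have
\[
G_{n+1}=\mathbf F''(\mathbf Q)[\xi,A_n]+\widetilde G_{n+1},
\]
where $\widetilde G_{n+1}$ involves only $A_1,\dots,A_{n-1}$. Consider
\[
C_n(p)=\big(\mathbf F''(\mathbf Q)[\xi,e_{n\lambda}],e_{(n+1)\lambda}\big),\qquad d_n=p-2+\kappa_1-\Re\kappa_n-\Re\kappa_{n+1}.
\]
The integral converges and is analytic on the open set $\{d_n>0\}$. This set contains all $p$ with $(n+1)\lambda\ge1$, since $\kappa_1>\Re\kappa_n$.

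\begin{lemma}\label{lem:C}
$C_n$ does not vanish identically on any interval.
\end{lemma}
\proof We have $d_n\to-2/3$ as $p\to7/3$. So every component of $\{d_n>0\}$ has a right endpoint $p_1<7/3$. There $d_n=0$ and $(n+1)\lambda<1$, so $d_n$ is analytic near $p_1$. By \eqref{eq:grow}--\eqref{eq:tail}, to the left of $p_1$ we have
\[
C_n=\pi(p^2-1)\,c_Q^{p-2}\,t_\xi\,c_{e_{n\lambda}}c_{e_{(n+1)\lambda}}\int_1^\infty r^{1-p}e^{-d_nr}dr+\text{(analytic at $p_1$)}.
\]
The factors $c$ do not vanish. The function $t_\xi$ is analytic on $(2,7/3)$, and it is not identically zero by Lemma \ref{lem:limit}. By Lemma \ref{lem:sing}, $C_n$ cannot vanish on the component. \qed

\begin{theorem}\label{th:FGR}
For each $n\ge2$ the zeros of $\Gamma_n$ have no accumulation point in $(2,7/3)$. The same is true of the set $\mathcal E$.
\end{theorem}
\proof We argue by induction. For $n=2$ we use Lemma \ref{lem:limit} and $\mathcal J_2=(2,7/3)$. We assume the claim for some $n\ge2$, and we first show that $\Gamma_{n+1}$ vanishes on no component of $\mathcal J_{n+1}=\{n\lambda<1\}$.

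Suppose it does. Only finitely many components lie to the right of a given point, so we can take the rightmost component on which $\Gamma_{n+1}\equiv0$. By Lemma \ref{lem:limit} its right endpoint $p_*$ is less than $7/3$. So $n\lambda(p_*)=1$. Let $p_1$ be the supremum of the $p'\ge p_*$ such that
\[
n\lambda\le1\quad\text{and}\quad2\kappa_n<p-1\qquad\text{on }[p_*,p'].
\]
Since $\kappa_n\to1$ as $p\to7/3$, we have $p_*\le p_1<7/3$.

\medskip\noindent{\it Continuation of $A_n$.} We claim that $d_n>0$ on $[p_*,p_1]$. We only need to consider points where $(n+1)\lambda<1$. There the strict concavity of $\sqrt{1-\mu}$ gives $1+\kappa_{n+1}<\kappa_1+\kappa_n$, so $d_n>p-1-2\kappa_n\ge0$. Also $[p_*,p_1]\subset\mathcal J_n$, and on this interval $(n+1)\lambda+\Re\kappa_{n+1}\le3/2$.

Hence, for $p$ in a neighborhood of $[p_*,p_1]$, we can consider the problem
\begin{equation}\label{eq:Y}
\cL_{n\lambda}Y=G_n,\qquad\big(\mathbf F''(\mathbf Q)[\xi,Y]+\widetilde G_{n+1},e_{(n+1)\lambda}\big)=0,
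\end{equation}
for $Y$ in $X^2_{-\gamma}$ for all $\gamma>\Re\kappa_n$. The solutions of the first equation form a line with direction $e_{n\lambda}$. By Lemma \ref{lem:C}, problem \eqref{eq:Y} has a unique solution $Y(p)$ outside a discrete set, and $Y(p)$ is meromorphic. Where $n\lambda<1$ and $C_n\ne0$, we have $Y=A_n$ if and only if $\Gamma_{n+1}=0$.

Set $b_\pm(p)=b_{Y(p)}(\pm\kappa_n)$, see \eqref{eq:b}. The function $S$ decays at any rate less than $p-1-\kappa_n$ when $n\lambda\le1$. So $b_\pm$ are meromorphic where $0<2\kappa_n<p-1$. Near a point where $\kappa_n=0$, the function $b_{Y(p)}(\varkappa)$ is meromorphic in $p$ and holomorphic in $\varkappa$ near $0$. By \eqref{eq:grow}--\eqref{eq:tail}, on an interval where $0<2\kappa_n<p-1$ we have:
\begin{itemize}
\item[(i)] $b_+\equiv0$ if and only if $Y=A_n$, that is, if and only if $\Gamma_{n+1}\equiv0$;
\item[(ii)] $b_+\equiv b_-\equiv0$ is impossible, since it implies $t_{A_n}\equiv0$, that is $\Gamma_n\equiv0$.
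\end{itemize}
The product $b_+b_-$ is even in $\kappa_n$, so it is meromorphic also across the zeros of $\kappa_n$. It vanishes to the left of $p_*$ by (i), and therefore it vanishes up to $p_1$. So one of $b_\pm$ vanishes identically on a left neighborhood of $p_1$. There are two cases.

\medskip\noindent{\it The case $2\kappa_n<p-1$ at $p_1$.} By the definition of $p_1$, the function $1-n\lambda$ changes sign at $p_1$, so it has there a zero of odd order. Continuation along a small circle around $p_1$ exchanges $b_+$ and $b_-$. So both vanish, against (ii).

\medskip\noindent{\it The case $2\kappa_n=p-1$ at $p_1$.} Now $p_1$ lies in a component of $\mathcal J_{n+1}$ to the right of $p_*$. By (i) and the choice of $p_*$ we have $b_+\not\equiv0$, hence $b_-\equiv0$. The function $b_+$ is meromorphic near $p_1$. Inserting \eqref{eq:grow} in \eqref{eq:b} we get
\[
b_-=-\frac{p+1}{4\kappa_n}\,c_Q^{p-1}\,b_+\int_1^\infty r^{1-p}e^{-(p-1-2\kappa_n)r}dr+\text{(meromorphic at $p_1$)}.
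\]
This contradicts Lemma \ref{lem:sing}.

\medskip\noindent{\it Conclusion.} The zeros of $\Gamma_{n+1}$ are thus isolated in $\mathcal J_{n+1}$. Suppose that they accumulate from one side at a point $p'$ with $n\lambda(p')=1$. The family $Y(p)$ is defined near $p'$ as above, and on that side $b_+$ is a meromorphic function of $|p-p'|^{1/2}$. Its zeros accumulate at $p'$, so $b_+\equiv0$. By (i), $\Gamma_{n+1}$ vanishes on an interval, which we have excluded. This completes the induction.

On a compact subinterval of $(2,7/3)$ the function $1/\lambda$ is bounded and takes integer values finitely many times. So $\mathcal E$ meets such an interval in a finite set. \qed

\section{Spectral coordinates}\label{sec:coo}

From now on $p\notin\mathcal E$ is fixed, and $N\ge2$ satisfies $(N-1)\lambda<1<N\lambda$. We set $\varrho=e^{-c\langle x\rangle}$, with $c>0$ much smaller than all the exponential rates which occur. We denote by $P_d$ the Riesz projection of $\cH$ associated with $\{0,\pm\lambda\}$.

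\subsection{The refined profile}

\begin{lemma}\label{lem:profile}
There are real radial functions $\varphi_{mn}$, with $(\varphi_{10},\varphi_{01})=\xi$, and a real polynomial $\widetilde\lambda$ with $\widetilde\lambda(0)=\lambda$, such that the following holds. For small $z\in\C$ set
\[\begin{aligned}
\varphi[z]&=Q+\sum_{1\le m+n<N}z^m\overline z^n\varphi_{mn},\\
\resto[z]&=(-\Delta+1)\varphi-F(\varphi)-\widetilde\lambda(|z|^2)(z\partial_z-\overline z\partial_{\overline z})\varphi .
\end{aligned}\]
Then
\begin{equation}\label{eq:resid}\begin{aligned}
&(\resto,\overline\resto)=-\sum_{m+n=N}z^m\overline z^nG_{mn}+\resto_1,\\
&|\resto_1|+|\nabla\resto_1|+|z||D_z\resto_1|\lesssim|z|^{N+\delta}e^{-\delta r}.
\end{aligned}\end{equation}
The $G_{mn}=\sigma_1G_{nm}$ are real and radial, and $G_{N0}=G_N$. The $\varphi_{mn}$ and $G_{mn}$ decay exponentially with all their derivatives.
\end{lemma}
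\proof We expand $(\resto,\overline\resto)$ formally. For $m\ge n$ and $2\le m+n<N$, the coefficient of $z^m\overline z^n$ vanishes if
\[
\cL_{(m-n)\lambda}(\varphi_{mn},\varphi_{nm})=G_{mn}+\delta_{m,n+1}\lambda_n\sigma_3\xi .
\]
Here $G_{mn}$ is determined by the terms of lower degree, and $\lambda_n$ is the $n$-th coefficient of $\widetilde\lambda$. The equations with $m<n$ follow by conjugation. If $m=n$ the system reduces to a scalar equation for $L_+$. If $m=n+1$ we choose $\lambda_n$ so that the right hand side is orthogonal to $\xi$. So in all cases we can solve by Lemma \ref{lem:fred}(1). For $n=0$ we recover \eqref{eq:hom}. As in \eqref{eq:Abound}, and by elliptic regularity, $\varphi_{mn}$ and its derivatives are $O(Qe^{(m+n)\lambda r})$.

For the remainder it is enough to compare $F(\varphi)$ with its Taylor polynomial of degree $N$. Let $\tau=|z|e^{\lambda r}$, and take $\delta$ with $(N+\delta)\lambda<p$. Where $\tau$ is small we have $\varphi=Q(1+O(\tau))$, and Taylor's formula gives the bound $Q^p\tau^{N+1}\le Q^p\tau^{N+\delta}$.

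Where $\tau\gtrsim1$, the Taylor polynomial is $O(Q^p\tau^{N+\delta})$. In this region $|\varphi|+|\nabla\varphi|+|z||D_z\varphi|\lesssim Q\tau^j$ for any real $j\in(N-1,1/\lambda)$. So $|F(\varphi)|\lesssim|z|^{pj}e^{-p(1-j\lambda)r}$, where $pj>2(N-1)\ge N$. In both regions the same bounds hold after applying $\nabla$ or $|z|D_z$. \qed

\medskip
We set $G^\perp_{mn}=\sigma_3(1-P_d)\sigma_3G_{mn}$. The difference $G_N-G_{N0}^\perp$ belongs to $\cL_{N\lambda}(\operatorname{Ran}P_d)$. Hence
\begin{equation}\label{eq:FGR}
(G_{N0}^\perp,e_{N\lambda})=\Gamma_N\ne0 .
\end{equation}

\subsection{Modulation}

Let $E(u)=\int\big(\frac12|\nabla u|^2-\frac1{p+1}|u|^{p+1}\big)$, $\Pi_0(u)=\frac12\int|u|^2$ and $\Pi(u)=\frac12\Im\int\overline u\nabla u$. Equation \eqref{NLS} is $\dot u=X(u):=-\im\nabla E(u)$. For $\Theta=(\vartheta,y,\omega,v,z)$, with $(\omega,v,z)$ near $(1,0,0)$, we set
\[
\Phi(\Theta)=e^{\im\vartheta}\Psi(\cdot-y),\qquad\Psi=e^{\frac\im2v\cdot x}\omega^{k/2}\varphi[z](\sqrt\omega\,x).
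\]
At $\Theta_*=(0,0,1,0,0)$ the vectors $(\partial_j\Phi,\overline{\partial_j\Phi})$, where $\partial_j=\partial_{\Theta_j}$, form a basis of $\operatorname{Ran}P_d$. So $\Omega$ is nondegenerate on the tangent spaces of the image of $\Phi$.

A direct computation gives $X(\Phi)=D\Phi\,\Theta_0-\im\mathsf R$, where
\[
\Theta_0=\big(\omega+|v|^2/4,\ v,\ 0,\ 0,\ -\im\omega\widetilde\lambda z\big)
\]
and $\mathsf R$ is obtained from $\omega\resto[z]$ as $\Phi$ is from $\varphi[z]$. Splitting off the tangential part of $-\im\mathsf R$, we write
\begin{equation}\label{eq:XPhi}
X(\Phi)=D\Phi\,\widetilde\Theta-\im\mathsf R^\perp,\qquad\langle\mathsf R^\perp,\partial_j\Phi\rangle=0,\qquad|\widetilde\Theta-\Theta_0|\lesssim|z|^N .
\end{equation}
Suppose $|\omega-1|+|v|+|z|\lesssim\epsilon$. For $\vartheta=0$ and $y=0$, \eqref{eq:resid} gives
\begin{equation}\label{eq:Rperp}
(\mathsf R^\perp,\overline{\mathsf R^\perp})=-\sum_{m+n=N}z^m\overline z^nG^\perp_{mn}+O(\epsilon^\delta|z|^N\varrho).
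\end{equation}
The error obeys the same bound after applying $\nabla$ or $|z|D_z$. The derivatives of $\mathsf R^\perp$ in $\vartheta,y,\omega,v$ are $O(|z|^N\varrho)$.

Let $u$ be a solution with $\|u(0)-Q\|_{H^1}\le\epsilon\ll1$. By (K4) and the implicit function theorem there is a $C^1$ function $\Theta(t)$, with $\Theta(0)=\Theta_*+O(\epsilon)$, such that
\begin{equation}\label{eq:ansatz}
u=\Phi(\Theta)+\eta,\qquad\Omega(\eta,\partial_j\Phi)=0,\qquad|\omega-1|+|v|+|z|+\|\eta\|_{H^1}\lesssim\epsilon .
\end{equation}
We write $\eta=e^{\im\vartheta}\zeta(\cdot-y)$, $\bz=(\zeta,\overline\zeta)$ and $\Xi=\dot\Theta-\widetilde\Theta$.

\begin{lemma}\label{lem:mod}
We have
\begin{equation}\label{eq:Xi}
|\Xi|\lesssim\epsilon\|\zeta\|_{L^6},\qquad|\dot z+\im\lambda z|\lesssim\epsilon(|z|+\|\zeta\|_{L^6}).
\end{equation}
With $\widetilde\cH=\cH-\im P_d$ and $A(t)=(\dot\vartheta-1)\sigma_3+\im\dot y\cdot\nabla$ we have
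\begin{equation}\label{eq:zeta}
\im\dot\bz=(\widetilde\cH+A(t))\bz-\sum_{m+n=N}z^m\overline z^n\sigma_3G^\perp_{mn}+S_1,
\end{equation}
where
\begin{align}
|S_1|&\lesssim|\zeta|^p+\varrho\big(\epsilon|\zeta|+|\zeta|^2+\epsilon\|\zeta\|_{L^6}+\epsilon^\delta|z|^N\big),\label{eq:S1}\\
|\nabla S_1|&\lesssim|\zeta|^{p-1}|\nabla\zeta|+\varrho\big((\epsilon+|\zeta|)|\nabla\zeta|+|\zeta|+|\zeta|^2+\|\zeta\|_{L^6}+|z|^N\big).\label{eq:dS1}
\end{align}
\end{lemma}
\proof Let $\mathcal N=F(\Phi+\eta)-F(\Phi)-F'(\Phi)\eta$. Then
\begin{equation}\label{eq:eta}
\dot\eta+D\Phi\,\Xi=-\im\nabla^2E(\Phi)\eta+\im\mathcal N-\im\mathsf R^\perp .
\end{equation}
We apply $\Omega(\cdot,\partial_j\Phi)$. The orthogonality conditions give $\Omega(\dot\eta,\partial_j\Phi)=-\Omega(\eta,D\partial_j\Phi\,\dot\Theta)$. Differentiating \eqref{eq:XPhi} in $\Theta_j$ gives
\[
\langle\eta,\nabla^2E(\Phi)\partial_j\Phi\rangle=-\Omega(\eta,D\partial_j\Phi\,\widetilde\Theta)+\langle\eta,\partial_j\mathsf R^\perp\rangle .
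\]
Therefore
\begin{equation}\label{eq:mod}
\Omega(D\Phi\,\Xi,\partial_j\Phi)-\Omega(\eta,D\partial_j\Phi\,\Xi)=\langle\eta,\partial_j\mathsf R^\perp\rangle-\langle\mathcal N,\partial_j\Phi\rangle .
\end{equation}
Since $p>2$, we have
\begin{equation}\label{eq:F}
|F'(\Phi+\eta)-F'(\Phi)|\lesssim|\Phi|^{p-2}|\eta|+|\eta|^{p-1},\qquad|\mathcal N|\lesssim|\Phi|^{p-2}|\eta|^2+|\eta|^p .
\end{equation}
So \eqref{eq:mod} yields $|\Xi|\lesssim|z|^{N-1}\|\zeta\|_{L^6}+\|\zeta\|_{L^6}^2$, and \eqref{eq:Xi} follows.

Equation \eqref{eq:zeta} is \eqref{eq:eta} in the moving frame. The term $S_1$ collects $F(\Psi+\zeta)-F(\Psi)-F'(Q)\zeta$, the term $D\Phi\,\Xi$, the error in \eqref{eq:Rperp}, and $\im P_d\bz$. The last one is $O(\epsilon\|\zeta\|_{L^6}\varrho)$ with its gradient, by \eqref{eq:ansatz}. The bounds follow from \eqref{eq:F} and $F'(\Psi)-F'(Q)=O(\epsilon\varrho)$. \qed

\medskip
The next lemma is where the Hamiltonian structure is used.

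\begin{lemma}\label{lem:action}
There is a function $I(z)=|z|^2+O(|z|^3)$ such that
\begin{equation}\label{eq:dI}
\frac d{dt}I(z)=-\sum_{m+n=N}(m-n)\Im\big[\overline z^mz^n(\bz,G^\perp_{mn})\big]+O\big(\epsilon^\delta(|z|^{2N}+\|\zeta\|_{L^6}^2)\big).
\end{equation}
\end{lemma}
\proof The function $(E-|\Pi|^2/\Pi_0)\Pi_0^{-1-1/\sigma}$ is invariant under phase shifts, translations, boosts and scaling. So its value at $\Phi(\Theta)$ depends only on $z$, and it is $C^3$ because $p>2$. We have $E(Q)=-\frac\sigma{1+\sigma}\Pi_0(Q)$ and
\[
\Pi_0(\varphi[z])=\Pi_0(Q)+O(|z|^2),\qquad(E+\Pi_0)(\varphi[z])=(E+\Pi_0)(Q)+\tfrac\lambda2|z|^2+O(|z|^3).
\]
So the variation of $\Pi_0$ cancels at second order. After subtracting a constant and multiplying by a positive one, we obtain a function $I$ with $dI=d|z|^2+O(|z|^2)$.

By \eqref{eq:XPhi}, the functions $E$, $\Pi_0$ and $\Pi$ have zero derivative along $D\Phi\,\widetilde\Theta$. Here we use that $\im\Phi$ and $\nabla\Phi$ are tangent vectors. Hence $\dot I=dI(\Xi)$. Define $Z$ by $dI=\Omega(D\Phi\,Z,D\Phi\,\cdot)$. Since $(\sigma_3\xi,\xi)=1$, we have $Z=(0,0,0,0,-2\im z)+O(\epsilon|z|)$. By \eqref{eq:mod},
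\[
\dot I=-\Omega(D\Phi\,\Xi,D\Phi\,Z)=-\langle\eta,D\mathsf R^\perp Z\rangle+O(|z|\|\zeta\|_{L^6}^2).
\]
By \eqref{eq:Rperp}, the first term is $-2\sum(m-n)\Im\big[\overline z^mz^n\int\zeta\,(G^\perp_{mn})^+\big]$ up to an error $O(\epsilon^\delta|z|^N\|\zeta\|_{L^6})$. This gives \eqref{eq:dI}, because $G^\perp_{mn}=\sigma_1G^\perp_{nm}$. \qed

\section{Linear dispersion}\label{sec:lin}

Let $\ba=2/\theta$, so that $(\ba,p+1)$ is an admissible pair. On a time interval $[0,T]$ we set
\[
\cS=L^2_tL^6_x\cap L^{\ba}_tL^{p+1}_x,\qquad\cS'=L^2_tL^{6/5}_x+L^{\ba'}_tL^{(p+1)'}_x .
\]
Fix $q$ with $(p+1)'\le q<3(p-1)/2$, which is possible because $p>2$. Then $\gamma_q:=\frac32(\frac1q-\frac12)$ satisfies $\sigma/2<\gamma_q\le1/\ba<1/2$. By Lemma \ref{lem:lower} we have $(N-1)\sigma<1$. So we can fix $\alpha$ with
\begin{equation}\label{eq:alpha}
\frac\sigma2<\alpha<\min\Big\{\gamma_q,\frac1{2(N-1)}\Big\}.
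\end{equation}
We use the weight $w(t)=(1+t/T_0)^\alpha$ with $T_0\ge1$.

Let $A(t)=a_0(t)\sigma_3+\im a_1(t)\cdot\nabla$, with real continuous coefficients bounded by $\epsilon_*$. Let $\cH_0=\sigma_3(-\Delta+1)$, and let $\cU(t,s)$ be the propagator of $\im\partial_t=\cH_0+A(t)$. It differs from the free flow by a translation and a phase. So it satisfies the dispersive estimates and the Strichartz estimates of \cite{KT}. The constants below do not depend on $T$, $T_0$ or $A$.

\begin{lemma}\label{lem:free}
We have
\[
\|w\,\cU(t,0)f\|_\cS\lesssim\|f\|_{L^2\cap L^q},\qquad\Big\|w\int_0^t\cU(t,s)S(s)ds\Big\|_\cS\lesssim\|wS\|_{\cS'}.
\]
\end{lemma}
\proof Interpolation between the Strichartz and the dispersive estimates gives $\|\cU(t,0)f\|_{\cS([\tau,2\tau])}\lesssim\tau^{-\gamma_q}\|f\|_{L^q}$. We sum over dyadic $\tau\ge1$ and use $\alpha<\gamma_q$.

For the second estimate we decompose in time, much as in \cite{KT,Fo}. Let $I_j=\{t:2^j\le1+t/T_0<2^{j+1}\}$, and consider the part of the Duhamel operator which goes from $I_l$ to $I_j$, with $j\ge l$. It is bounded for any two admissible pairs. Let $j\ge l+2$. If on both sides we use the same pair, with time exponent $b\in\{2,\ba\}$, the dispersive estimate bounds its norm by
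\[
C|I_j|^{1/b}|I_l|^{1/b}|I_j|^{-2/b}=C2^{-(j-l)/b}.
\]
The pair $(\ba,p+1)$ interpolates between $(2,6)$, with weight $2/\ba$, and $(\infty,2)$. So also in the two mixed cases the norm is at most $C2^{-(j-l)/\ba}$. The weight costs $2^{\alpha(j-l)}$, and $\alpha<1/\ba$. We sum by Young's inequality for sequences, since the time exponents are at most $2$ in $\cS'$ and at least $2$ in $\cS$. \qed

\medskip
In the next lemma $o(1)$ tends to $0$ with $\epsilon_*+1/T_0$.

\begin{lemma}\label{lem:lin}
The operators $\varrho(\widetilde\cH-\mu-\im0)^{-1}\varrho$ are well defined for all $\mu\in\R$. Let $\epsilon_*+1/T_0$ be small, and let $\bz\in\cS$ solve $\im\dot\bz=(\widetilde\cH+A)\bz+S$ on $[0,T]$.
\begin{itemize}
\item[(1)] We have $\|\bz\|_\cS\lesssim\|\bz(0)\|_{L^2}+\|S\|_{\cS'}$ and $\|w\bz\|_\cS\lesssim\|\bz(0)\|_{L^2\cap L^q}+\|wS\|_{\cS'}$.
\item[(2)] Let $S=-\sum_js_j(t)\sigma_3H_j+S_1$, with finitely many fixed $H_j\in\varrho L^2$. Fix $\mu_j\in\R$ and set $Y_j=(\widetilde\cH-\mu_j-\im0)^{-1}\sigma_3H_j$. Then for every $\nu>0$
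\[\begin{aligned}
\Big\|w\varrho\Big(\bz-\sum_js_jY_j\Big)\Big\|_{L^2_{t,x}}\lesssim{}&\|\bz(0)\|_{L^2\cap L^q}+\|wS_1\|_{\cS'}+(\nu+o(1))\sum_j\|ws_j\|_{L^2}\\
&+C_\nu\sum_j\big(\|(\im\partial_t-\mu_j)(ws_j)\|_{L^2}+\|ws_j\|_{L^\infty}\big).
\end{aligned}\]
\end{itemize}
\end{lemma}
\proof Write $\widetilde\cH=\cH_0+\varrho B\varrho$ with $B$ bounded on $L^2$. Let $\bz^0$ solve $\im\dot\bz^0=(\cH_0+A)\bz^0+S$ with the same initial datum as $\bz$. Then
\begin{equation}\label{eq:BS}
(1-\cT_AB)\varrho\bz=\varrho\bz^0,\qquad\cT_Ah(t)=-\im\int_0^t\varrho\,\cU(t,s)\varrho h(s)\,ds .
\end{equation}
The kernel of $w\cT_Aw^{-1}$ has operator norm $O(\langle t-s\rangle^{\alpha-3/2})$, which is integrable. For $t-s$ in a compact subset of $(0,\infty)$ it converges uniformly in norm to the kernel of $\cT_0$ as $\epsilon_*+1/T_0\to0$, by the explicit formula for $\cU$. By Schur's test,
\begin{equation}\label{eq:Schur}
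\|w\cT_Aw^{-1}-\cT_0\|+\|\cT_A-\cT_0\|=o(1)\quad\text{as operators on }L^2_{t,x}.
\end{equation}

The operator $\cT_0$ is a convolution in time. Its symbol $-\varrho(\cH_0-\tau-\im0)^{-1}\varrho$ is compact, holomorphic for $\Im\tau>0$, continuous for $\Im\tau\ge0$, and it tends to $0$ at infinity. We claim that $1+\varrho(\cH_0-\tau-\im0)^{-1}\varrho B$ is one to one for $\Im\tau\ge0$.

An element of the kernel has the form $\varrho Y$, where $Y=-(\cH_0-\tau-\im0)^{-1}\varrho B\varrho Y$ is bounded and $\widetilde\cH Y=\tau Y$. Then $(\cH-\im-\tau)P_dY=0$. So $P_dY=0$ and $\cH Y=\tau Y$. If $\tau$ is not in the essential spectrum, then $Y\in L^2$, and so $Y=P_dY=0$. If $\tau=1$, then $Y\in\dot H^1\times H^1$, and $Y=0$ by Theorem \ref{th:spec}.

For $\tau>1$ we use the following identity. If $Y=(\cH_0-\tau-\im0)^{-1}\sigma_3H$ with $H=V\M Y+G$ exponentially decaying, then, since $\M$ is real and symmetric,
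\begin{equation}\label{eq:flux}
\Im(Y,\overline G)=\Im(Y,\overline H)=c_\tau\int_{|\mathbf k|^2=\tau-1}|\widehat{H^+}(\mathbf k)|^2dS,\qquad c_\tau>0 .
\end{equation}
In our case $G=0$. So the smooth function $\widehat{H^+}$ vanishes on the sphere, and $Y\in L^2$. Then $Y=0$ by (K3). The case $\tau\le-1$ follows by the symmetry $Y\mapsto\sigma_1\overline Y$.

By the Fredholm alternative and the Paley--Wiener theorem, $1-\cT_0B$ has a bounded causal inverse on $L^2_{t,x}$. By \eqref{eq:BS}--\eqref{eq:Schur}, $\|w\varrho\bz\|_{L^2_{t,x}}\lesssim\|w\bz^0\|_\cS$. We now treat $\varrho B\varrho\bz$ as a source in Lemma \ref{lem:free}. This gives the weighted estimate in (1), and the unweighted one is proved in the same way.

We turn to (2). The contributions of $\bz(0)$ and $S_1$ to \eqref{eq:BS} are bounded as in (1). Let $h_j=\varrho^{-1}\sigma_3H_j$. By \eqref{eq:Schur}, the contribution of $s_j$ to $w\varrho\bz$ is $\mathcal K(ws_jh_j)$ up to an error $o(1)\|ws_j\|_{L^2}$, where $\mathcal K=-(1-\cT_0B)^{-1}\cT_0$. The operator $\mathcal K$ is causal, with the bounded continuous symbol $\widehat{\mathcal K}(\tau)=\varrho(\widetilde\cH-\tau-\im0)^{-1}\varrho$. Hence
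\[
\|\widehat{\mathcal K}(\tau)-\widehat{\mathcal K}(\mu_j)\|\le\nu+C_\nu|\tau-\mu_j| .
\]
We extend $ws_j$ to a function in $H^1(\R)$ supported in $[-1,T+1]$, affine on the two added intervals. The added pieces have $H^1$ norm $O(\|ws_j\|_{L^\infty})$. Then (2) follows from Plancherel's theorem. \qed

\section{Asymptotic stability}\label{sec:main}

We can now state and prove the main result.

\begin{theorem}\label{th:main}
The set $\mathcal E$ of Definition \ref{def:E} has no accumulation points in $(2,7/3)$. Let $p\in(2,7/3)\setminus\mathcal E$ and $1\le q<3(p-1)/2$. There are $\epsilon_0>0$ and $C>0$ with the following property. If $u$ solves \eqref{NLS} and
\[
\epsilon:=\|u(0)-Q\|_{H^1}+\|u(0)-Q\|_{L^q}<\epsilon_0,
\]
then there are $\omega_+>0$, $v_+\in\R^3$, $\eta_+\in H^1$ and $C^1$ functions $\vartheta(t)$, $y(t)$ such that
\begin{equation}\label{eq:main}
\lim_{t\to+\infty}\big\|u(t)-e^{\im\vartheta(t)+\frac\im2v_+\cdot(x-y(t))}Q_{\omega_+}(x-y(t))-e^{\im t\Delta}\eta_+\big\|_{H^1}=0 .
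\end{equation}
Furthermore $|\omega_+-1|+|v_+|+\|\eta_+\|_{H^1}\le C\epsilon$, $\dot y\to v_+$ and $\dot\vartheta\to\omega_++|v_+|^2/4$.
\end{theorem}
\proof The first sentence is part of Theorem \ref{th:FGR}. By interpolation with $L^2$ we may assume $q\ge(p+1)'$. We use the decomposition \eqref{eq:ansatz}. We have $\|\zeta(0)\|_{H^1\cap L^q}\lesssim\epsilon$, and the coefficients of $A(t)$ in \eqref{eq:zeta} are $O(\epsilon)$. On $[0,T]$ set
\[
\mathbf A=\|w|z|^N\|_{L^2},\qquad\mathbf B=\|w\zeta\|_\cS,\qquad\mathbf C=\|wz\|_{L^\infty},\qquad\epsilon_1=\epsilon^{1-2\alpha(N-1)}.
\]
The exponent in $\epsilon_1$ is positive by \eqref{eq:alpha}. We assume $\mathbf B\le\sqrt{\epsilon_1}$ and we prove
\begin{equation}\label{eq:boot}
\mathbf A+\mathbf B+\mathbf C\lesssim\epsilon_1 .
\end{equation}
By continuity in $T$, \eqref{eq:boot} then holds on $[0,\infty)$. We will choose first $\nu$ small, then $T_0$ large, and finally $\epsilon_0$ small. We write $o(1)$ for quantities which the last two choices make as small as we wish.

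\medskip\noindent{\it The continuous modes.} Let $1/\ell=1-(p+1)/\ba=(p-1)\sigma/2$. Since $\alpha>\sigma/2$, we have $w^{1-p}\in L^\ell(\R_+)$. By H\"older's inequality, for any $h$,
\begin{equation}\label{eq:power}
\big\||\zeta|^{p-1}h\big\|_{L^{\ba'}_tL^{(p+1)'}_x}\le\|w^{1-p}\|_{L^\ell}\,\mathbf B^{p-1}\|h\|_{L^{\ba}_tL^{p+1}_x}\le o(1)\|h\|_\cS .
\end{equation}
We take $h=w\zeta$, and we estimate the other terms of \eqref{eq:S1} in $L^2_tL^{6/5}_x$. This gives $\|wS_1\|_{\cS'}\le o(1)(\mathbf A+\mathbf B)$. By Lemma \ref{lem:lin}(1),
\begin{equation}\label{eq:B}
\mathbf B\lesssim\epsilon+\mathbf A .
\end{equation}

For $m+n=N$ let $\mu_{mn}=(m-n)\lambda$ and $Y_{mn}=(\widetilde\cH-\mu_{mn}-\im0)^{-1}\sigma_3G^\perp_{mn}$. By \eqref{eq:Xi},
\[
|(\im\partial_t-\mu_{mn})(wz^m\overline z^n)|\lesssim(\epsilon+T_0^{-1})\,w\,(|z|^N+\|\zeta\|_{L^6}).
\]
Also $w|z|^N\lesssim\epsilon\,\mathbf C$. So Lemma \ref{lem:lin}(2) and \eqref{eq:B} give
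\begin{equation}\label{eq:g}
\Big\|w\varrho\Big(\bz-\sum_{m+n=N}z^m\overline z^nY_{mn}\Big)\Big\|_{L^2_{t,x}}\lesssim\epsilon+(\nu+o(1))(\mathbf A+\mathbf C).
\end{equation}

\medskip\noindent{\it The discrete mode.} In \eqref{eq:dI} we replace $\bz$ by $\sum z^m\overline z^nY_{mn}$. We obtain a homogeneous polynomial of degree $2N$ in $(z,\overline z)$. The coefficient of $|z|^{2N}$ is $-\mathbf\Gamma$, where
\[
\mathbf\Gamma=\sum_{m+n=N}(m-n)\Im(Y_{mn},G_{mn}^\perp).
\]
We have $P_dY_{mn}=0$ and $\cL_{\mu_{mn}}Y_{mn}=G^\perp_{mn}$. If $m,n\ne0$, then $|\mu_{mn}|<1$ and $Y_{mn}$ is the only $L^2$ function with these properties, so it is real. Since $Y_{0N}=\sigma_1\overline{Y_{N0}}$, we get $\mathbf\Gamma=2N\Im(Y_{N0},G^\perp_{N0})$.

By \eqref{eq:flux}, $\mathbf\Gamma\ge0$. Suppose $\mathbf\Gamma=0$. Then the radial function $H^+=(V\M Y_{N0}+G^\perp_{N0})^+$ is orthogonal to $r^{-1}\sin(r\sqrt{N\lambda-1})$. So $Y_{N0}\in X^2_\gamma$ for some $\gamma>0$. By Lemma \ref{lem:fred}(2) this contradicts \eqref{eq:FGR}. Hence $\mathbf\Gamma>0$.

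Each other monomial $z^j\overline z^l$ has $j\ne l$. By \eqref{eq:Xi},
\[
z^j\overline z^l=\frac{\im}{(j-l)\lambda}\frac d{dt}(z^j\overline z^l)+O\big(\epsilon(|z|^{2N}+\|\zeta\|_{L^6}^2)\big).
\]
So there is a real function $\widetilde I=I+O(|z|^{2N})$, comparable to $|z|^2$, such that
\[
\frac d{dt}\widetilde I=-\mathbf\Gamma|z|^{2N}+\mathfrak e(t),\qquad\int_0^Tw^2|\mathfrak e|\,dt\lesssim\epsilon^2+\epsilon\mathbf A+(\nu+o(1))(\mathbf A^2+\mathbf C^2).
\]
Here we used \eqref{eq:B} and \eqref{eq:g}. We multiply by $w^2$ and integrate. For $\nu$ small this yields
\[
\mathbf A^2+\mathbf C^2\lesssim\epsilon^2+\int_0^T(w^2)'|z|^2dt .
\]
Let $T_1=\epsilon^{-2(N-1)}$. The times $t\le T_1$ contribute at most $C\epsilon^2w(T_1)^2\lesssim\epsilon_1^2$. For $t\ge T_1$ we use $(w^2)'\le w^2/(1+t)$ and Young's inequality:
\[
(w^2)'|z|^2\le\nu w^2|z|^{2N}+C_\nu(1+t)^{2\alpha-\frac N{N-1}} .
\]
By \eqref{eq:alpha} the last term is integrable, and its integral over $(T_1,\infty)$ is $O(\epsilon_1^2)$. Hence $\mathbf A+\mathbf C\lesssim\epsilon_1$. Together with \eqref{eq:B} this proves \eqref{eq:boot}. In particular $z(t)\to0$.

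\medskip\noindent{\it Scattering.} We differentiate \eqref{eq:zeta} in $x$. Derivatives commute with $\cH_0+A$, and their commutator with $\widetilde\cH$ maps $L^6$ into $L^{6/5}$. By (K4), $\nabla\zeta\in\cS$ on bounded intervals. We apply the unweighted estimate of Lemma \ref{lem:lin}(1), together with \eqref{eq:dS1} and with \eqref{eq:power} for $h=\nabla\zeta$. We get
\[
\|\nabla\zeta\|_\cS\lesssim\epsilon+\mathbf A+\mathbf B+o(1)\|\nabla\zeta\|_\cS .
\]
So $\nabla\zeta\in\cS$ on $[0,\infty)$. By \eqref{eq:eta} and the same bounds, $\im\dot\eta+\Delta\eta$ and its gradient belong to $\cS'$ on $[0,\infty)$. By the Strichartz estimates, $e^{-\im t\Delta}\eta(t)$ converges in $H^1$ to some $\eta_+$.

The orthogonality conditions in \eqref{eq:ansatz} give $\Pi_0(u)=\Pi_0(\Phi)+\Pi_0(\eta)$ and $\Pi(u)=\Pi(\Phi)+\Pi(\eta)$. The left hand sides are conserved, and $\Pi_0(\eta)$ and $\Pi(\eta)$ converge. We have $\Pi_0(\Phi)=\omega^\sigma\Pi_0(\varphi[z])$ and $\Pi(\Phi)=\frac v2\Pi_0(\Phi)$. Since $z\to0$, it follows that $\omega$ and $v$ converge to some $\omega_+$ and $v_+$. This proves \eqref{eq:main}, and the bounds on the limits follow from \eqref{eq:ansatz}.

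Finally, scattering implies $\|\eta(t)\|_{L^6}\to0$. So $\Xi\to0$ by \eqref{eq:Xi}, and \eqref{eq:XPhi} gives the limits of $\dot y$ and $\dot\vartheta$. \qed

\end{document}
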